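\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\newcommand{\R}{\mathbf R}
\newcommand{\CP}{\mathbf{CP}}
\newcommand{\HP}{\mathbf{HP}}
\newcommand{\Lg}{\mathfrak g}
\newcommand{\Lt}{\mathfrak t}
\newcommand{\Ls}{\mathfrak s}
\newcommand{\m}{\mathfrak m}
\newcommand{\p}{\mathfrak p}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\cohom}{cohom}
\DeclareMathOperator{\homrk}{homrk}
\DeclareMathOperator{\Ext}{Ext}
\newcommand{\Gp}{G_{\mathrm{princ}}}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\title{Homogeneity rank of positively curved manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a closed orientable positively curved manifold with an effective isometric action of vanishing homogeneity rank has no rational cohomology in odd degrees, and that it is rationally a sphere or a projective space if the group has rank at least five. This bound is sharp. Together with an analogue in odd dimensions, this determines the rational cohomology of all such manifolds of maximal homogeneity rank in dimensions $n\geq60$.
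\end{abstract}

\maketitle

\section{Introduction}

Consider a smooth action of a compact Lie group $G$ on a connected $n$-manifold $M$, with principal isotropy group $\Gp$ and cohomogeneity $\cohom(G,M)=\dim M/G$. Its \emph{homogeneity rank}, defined by P\"uttmann~\cite{Pu}, is
\[ \homrk(G,M)=\rk G-\rk\Gp-\cohom(G,M). \]
This integer has the parity of $n$. Put $\e=0$ if $n$ is even and $\e=1$ if $n$ is odd. If $M$ is closed with positive sectional curvature and the action is isometric, then $\homrk(G,M)\leq\e$. When equality holds we say that the homogeneity rank is \emph{maximal}.

A representation has vanishing homogeneity rank exactly when the action on its unit sphere has maximal homogeneity rank. The lists of Kac~\cite{Kac} and of Gorodski and Podest\`a~\cite{GP} therefore describe the irreducible actions of this kind on round spheres. Behind them lies the question of which positively curved manifolds carry such an action at all. Three well known classifications are special cases of it: that of homogeneous spaces, by Wallach~\cite{Wa} and B\'erard-Bergery~\cite{BB}; that of manifolds of maximal symmetry rank, where $G$ is a torus, by Grove and Searle~\cite{GS1}; and that of even-dimensional manifolds of cohomogeneity one, by Verdiani~\cite{V}. Eschenburg's inhomogeneous flag manifold also has an action of vanishing homogeneity rank, by $\mathbf U(2)$ with cohomogeneity two (see~\cite{GSZ}). So the class contains all the classical even-dimensional examples.

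In this paper we treat arbitrary groups and arbitrary cohomogeneity, with no assumption on the topology of $M$ or on the isotropy groups. Our results are the following two theorems.

\begin{thm}\label{thm:cm}
Let a compact connected Lie group $G$, with maximal torus $T$, act isometrically and with maximal homogeneity rank on a closed orientable positively curved manifold $M^n$. Then $H^*_T(M;\mathbf Q)$ vanishes in odd degrees and is a Cohen--Macaulay module of dimension $\rk G-\e$ over $H^*(BT;\mathbf Q)$. In particular, if $n$ is even, all odd Betti numbers of $M$ vanish.
\end{thm}

\begin{thm}\label{thm:main}
In the situation of Theorem~\ref{thm:cm}, let the action be effective and assume one of the following:
\begin{enumerate}
\item[(a)] $n$ is even and $\rk G\geq5$;
\item[(b)] $n$ is odd and $\rk G\geq6$;
\item[(c)] $n\geq60$.
\end{enumerate}
Then $M$ has the rational cohomology ring of $S^n$, $\CP^{n/2}$ or $\HP^{n/4}$.
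\end{thm}

The simply connected manifolds in Theorem~\ref{thm:main} are thus rationally elliptic, as Bott's conjecture predicts. The bound in~(a) is sharp, because $\mathbf F_4$ is transitive on the Cayley plane and on the Wallach space $\mathbf F_4/\mathbf{Spin}(8)$. The $13$-dimensional Berger space shows that (b) fails in rank four, and we do not know whether it holds in rank five. We do not determine the cohomology ring in the remaining low ranks, nor the diffeomorphism type.

Wilking~\cite{W1,W2} obtained homotopy classifications when $\rk G\geq n/4+1$, when $\dim G\geq2n-6$, and when $n\geq18(\cohom(G,M)+1)^2$. Maximal homogeneity rank implies none of these conditions, as the action of $\mathbf{SU}(k)\times\mathbf{SU}(k)$ on $\CP^{k^2-1}$, $k\geq4$, shows. In even dimensions, Kennard, Wiemeler and Wilking~\cite{KWW} reached the conclusion of Theorem~\ref{thm:main} for tori of rank seven, and Nienhaus~\cite{N} for rank six, \emph{assuming} that the odd Betti numbers vanish. Theorem~\ref{thm:cm} proves this assumption in our setting. Positive curvature alone does not imply it, according to recent constructions on $S^3\times S^3$ and $S^7\times S^7$; see~\cite{Wu}.

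The closest precedents of Theorem~\ref{thm:cm} are the theorem of Masuda and Panov~\cite{MP} on torus manifolds with acyclic faces and the theorem of Goertsches and Mare~\cite{GM} on cohomogeneity one actions. Our proof runs as follows. Maximality passes to fixed point sets of tori. By the soul theorem, the rank of the isotropy groups then cuts $M/G$ into finite quotients of cells. This gives a lower bound for the degrees in which $H_G^*(M)$ can fail to be Cohen--Macaulay. A duality theorem of Allday, Franz and Puppe~\cite{AFP,F} gives an upper bound, and maximality makes the two bounds meet. For Theorem~\ref{thm:main} we also use results from the preprints of Nienhaus~\cite{N} and of Nienhaus and Wulle~\cite{NW}.

\section{Preliminaries}

From now on $G$ is a compact connected Lie group of rank $r$, with maximal torus $T$ and Weyl group $W$. It acts isometrically, possibly with a kernel, on a closed connected orientable positively curved manifold $M$. We allow $M$ to be a point or a circle. Cohomology has real coefficients, which does not affect the statements above. We write $\nu_x$ for the normal space at $x$ to the orbit $G\cdot x$.

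\begin{thm}[P\"uttmann {\cite[Theorem 1.3]{Pu}}]\label{thm:Pu}
For all $x\in M$,
\[ \dim\nu_x^{G_x}\leq\rk G-\rk G_x-\homrk(G,M). \]
\end{thm}

By the theorem of Berger and Sugahara (see~\cite[\S1]{KWW}), a subtorus of $T$ of codimension at most $\e$ has a fixed point. This gives the bound $\homrk(G,M)\leq\e$. \emph{We assume for the rest of the paper that equality holds.} Then all isotropy groups have rank at most $r-\e$, and
\begin{equation}\label{eq:dim}
n+\e=\dim G+r-h,\qquad\text{where } h=\dim\Gp+\rk\Gp\geq0.
\end{equation}

\begin{prop}\label{prop:her}
Let $S\subset G$ be a torus with centralizer $Z$, and let $N$ be a component of $M^S$. Then $(Z,N)$ has maximal homogeneity rank. Moreover, for $x$ in a dense subset of $N$, we have $\nu_x^S=\nu_x^{G_x}$, and this space has dimension $\cohom(Z,N)$.
\end{prop}

\begin{proof}
The group $Z$ is connected of rank $r$, and $N$ is totally geodesic, orientable and of even codimension. Hence $\homrk(Z,N)\leq\e$.

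Among the $Z$-regular points of a given nonempty open subset of $N$, choose $x$ so that $G_x$ has least dimension and, subject to this, fewest components. Since $(\Lg/\Lg_x)^S=T_x(Z\cdot x)$, the normal space to $Z\cdot x$ in $N$ is $\nu_x^S$. Its dimension is therefore $\cohom(Z,N)$. For small $v\in\nu_x^S$, the isotropy group of $\exp v\in N$ is $(G_x)_v$, and this equals $G_x$ by the choice of $x$. So $\nu_x^S=\nu_x^{G_x}$, and Theorem~\ref{thm:Pu} gives
\[ \homrk(Z,N)=r-\rk Z_x-\dim\nu_x^S\geq r-\rk G_x-\dim\nu_x^{G_x}\geq\e.\qedhere \]
\end{proof}

The boundary of $M/G$ is the closure of the union of its orbit type strata of codimension one. We need the following form of the soul theorem; see~\cite[\S1]{GS2} and~\cite{W2}.

\begin{thm}[Soul theorem]\label{thm:soul}
If $M/G$ has nonempty boundary, then it is contractible, and the preimage in $M$ of its interior is equivariantly diffeomorphic to the normal bundle of an orbit.
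\end{thm}

\begin{prop}\label{prop:cell}
Suppose that $\Gp$ is finite, and let $M^\circ$ be the set of points with finite isotropy group. Then $M/G$ is contractible, and $H_c^*(M^\circ/G)$ is concentrated in degree $r-\e$.
\end{prop}

\begin{proof}
We have $\dim M/G=r-\e$, and we may assume that this is positive. Then $M^\circ\neq M$ by the theorem of Berger and Sugahara. We claim that $M\setminus M^\circ$ is the preimage of the boundary of $M/G$.

Let $\rk G_x=k\geq1$. Let $S$ be a maximal torus of $G_x$, and $N$ the component of $M^S$ through $x$. Then $S$ is a maximal torus of $G_y$ for all $y\in N$ near $x$. Take such a $y$ in the dense set of Proposition~\ref{prop:her}. Since $y$ is not a regular point, $\nu_y^S=\nu_y^{G_y}\neq\nu_y$. Choose a small vector $v\neq0$ in a nontrivial weight space of $S$ in $\nu_y$. The rank of $(G_y)_v$ is at least $k-1$. It is not $k$, for otherwise a $G_y$-translate of $v$ would lie in $\nu_y^S$, and $v$ would be fixed by $G_y$. So $x$ is a limit of points with isotropy of rank $k-1$. By induction, the points with isotropy of rank one are dense in $M\setminus M^\circ$.

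If $k=1$, the stratum of $M/G$ through $y$ has dimension
\[ \dim\nu_y^{G_y}=\cohom(Z,N)=r-1-\e, \]
by Proposition~\ref{prop:her}. Hence $y$ lies over the boundary. As the boundary is closed, all of $M\setminus M^\circ$ lies over it.

Conversely, a finite isotropy group $G_x$ preserves the orientations of $T_xM$ and of $T_x(G\cdot x)\cong\Lg$, because $G$ is connected. So it contains no reflection of $\nu_x$, and $x$ does not lie over a stratum of codimension one. Since $M^\circ$ is open, the claim follows.

By Theorem~\ref{thm:soul}, $M/G$ is contractible and $M^\circ/G$ is the quotient of $\R^{r-\e}$ by a finite linear group.
\end{proof}

Let $R=H^*(BT)$ be the symmetric algebra of $\Lt^*$, with maximal graded ideal $\m$. For a prime $\p\subset R$, let $S_\p$ be the identity component of the common kernel of the characters lying in $\p$. The localization theorem (see~\cite[Chapter~3]{AP}) says that
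\begin{equation}\label{eq:loc}
H_T^*(M)_\p\cong H_T^*(M^{S_\p})_\p.
\end{equation}
The torus $S_\p$ is nontrivial if $\p\neq\m$.

\section{The equivariant cohomology}

In this section we prove Theorem~\ref{thm:cm}. Put $R_G=H^*(BG)$ and $A=H_G^*(M)$. The ring $R_G$ is polynomial on $r$ generators whose degrees add up to $\dim G+r$. Moreover $R$ is finite and free over $R_G$, and $H_T^*(M)=R\otimes_{R_G}A$. So the first assertion of the theorem is equivalent to the same assertion for the $R_G$-module $A$.

Set
\[ M_i=\{x:\rk G_x\geq r-i\},\qquad Y_i=\{x:\dim T_x=\rk G_x=r-i\}. \]
Note that $M_i$ is empty for $i<\e$. The next statement combines Proposition~1.1, Corollary~1.2 and Theorem~1.3 of~\cite{F} with equivariant Poincar\'e duality. It holds for every closed orientable $G$-manifold, and for tori it is due to Allday, Franz and Puppe~\cite{AFP}.

\begin{thm}[Franz]\label{thm:F}
\begin{enumerate}
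\item[(a)] Restriction identifies $H_G^*(M_i,M_{i-1})$ with $H^*_{T,c}(Y_i)^W$. This $R_G$-module is zero or Cohen--Macaulay of dimension $r-i$.
\item[(b)] The connecting homomorphisms make the modules $H_G^{*+i}(M_i,M_{i-1})$ into a complex. Its $i$-th cohomology is isomorphic, as a graded module, to $\Ext^i_{R_G}(H_G^{*+n}(M),R_G)$.
\end{enumerate}
\end{thm}

We regrade this complex by putting $C^i=H_G^{*+i-\e}(M_i,M_{i-1})$. Subscripts on graded modules will denote degrees.

\begin{lem}\label{lem:C}
Each $C^i$ is concentrated in even nonnegative degrees, and $H^i(C)_0\cong H^{i-\e}(M/G)$.
\end{lem}

\begin{proof}
Let $S\subset T$ be a subtorus of dimension $r-i$ with centralizer $Z$, and let $N$ be a component of $M^S$. For $x\in N$ we have $\rk Z_x=\rk G_x$, since a maximal torus of $G_x$ containing $S$ lies in $Z$. Hence $N^\circ=N\cap Y_i$ is the set where $Z/S$ has finite isotropy. The space $Y_i$ is the topological disjoint union of the finitely many nonempty sets $N^\circ$, and these are permuted by $W$.

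The Weyl group $W_Z\subset W$ of $Z$ preserves $N^\circ$, and
\[ H^*_{T,c}(N^\circ)^{W_Z}=H^*_{Z,c}(N^\circ)=H^*(BS)\otimes H_c^*(N^\circ/Z). \]
Theorem~\ref{thm:F}(a) now gives
\begin{equation}\label{eq:strata}
H_G^*(M_i,M_{i-1})=\Bigl(\bigoplus H^*(BS)\otimes H_c^*(N^\circ/Z)\Bigr)^W.
\end{equation}
By Propositions~\ref{prop:her} and~\ref{prop:cell}, applied to the group $Z/S$ of rank $i$, each $H_c^*(N^\circ/Z)$ is concentrated in degree $i-\e$. This proves the first assertion.

By conjugacy of maximal tori in $G$, in $G_x$ and in $Z$, the space $(M_i\setminus M_{i-1})/G$ is the quotient of $\bigsqcup N^\circ/Z$ by $W$. So $H^*(M_i/G,M_{i-1}/G)$ is concentrated in degree $i-\e$, and pullback identifies it with the part of~\eqref{eq:strata} of that degree. The spectral sequence of the filtration $\{M_i/G\}$ gives the second assertion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cm}]
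We use induction on $n$. A subtorus that acts trivially only tensors $H_T^*(M)$ with a polynomial ring, so we may assume that the action has finite kernel. If $S\subset T$ is a nontrivial subtorus, then by Proposition~\ref{prop:her} and induction $H_T^*(M^S)$ is zero or Cohen--Macaulay of dimension $r-\e$. Thus $\Ext^i_R(H_T^*(M^S),R)=0$ for $i\neq\e$. By~\eqref{eq:loc}, the module
\[ \Ext_R^i(H_T^*(M),R)=R\otimes_{R_G}\Ext^i_{R_G}(A,R_G) \]
is supported at $\m$ for $i\neq\e$. By Theorem~\ref{thm:F}(b), $H^i(C)$ has finite length for $i>\e$.

Let $\mathcal H^j$ denote local cohomology at the maximal graded ideal of $R_G$. We first show that
\begin{equation}\label{eq:lower}
\mathcal H^j(A)_{<0}=0\qquad\text{for } j<r-\e.
\end{equation}
Let $B^i\subset K^i\subset C^i$ be the coboundaries and the cocycles. For $i>\e$ the quotient $K^i/B^i$ has finite length. The spectral sequence of the filtration $\{M_i\}$ then shows that the restriction map $A\to K^\e\subset H_G^*(M_\e)$ has kernel and cokernel of finite length. By Lemma~\ref{lem:C}, all these modules of finite length lie in nonnegative degrees, so the functors $\mathcal H^j(\,\cdot\,)_{<0}$ vanish on them. These functors therefore take the same values on $A$ and $K^\e$, and on $B^i$ and $K^i$ for $i>\e$.

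By Theorem~\ref{thm:F}(a), $\mathcal H^j(C^i)=0$ for $j<r-i$. For such $j$, the sequence $0\to K^i\to C^i\to B^{i+1}\to0$ gives a surjection $\mathcal H^{j-1}(B^{i+1})\to\mathcal H^j(K^i)$. Descending induction on $i$, starting from the empty statement for $i=r$, yields $\mathcal H^j(K^i)_{<0}=0$ for $j<r-i$. The case $i=\e$ is~\eqref{eq:lower}.

Next, graded local duality~\cite[\S3.6]{BH} says that $\Ext^i_{R_G}(A,R_G)_d$ is dual to $\mathcal H^{r-i}(A)_{-d-\dim G-r}$. Combining this with Theorem~\ref{thm:F}(b) and~\eqref{eq:dim}, we get
\begin{equation}\label{eq:dual}
H^i(C)_q\cong\Ext^i_{R_G}(A,R_G)_{q-\e-n}\cong\bigl(\mathcal H^{r-i}(A)_{-q-h}\bigr)^*.
\end{equation}
Let $i>\e$. The left side vanishes for $q<0$ by Lemma~\ref{lem:C}, and the right side vanishes for $q+h>0$ by~\eqref{eq:lower}. Only the case $q=h=0$ remains. Then $\Gp$ is finite, and $H^i(C)_0=H^{i-\e}(M/G)=0$ by Lemma~\ref{lem:C} and Proposition~\ref{prop:cell}.

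Thus $H^i(C)$ and $\Ext^i_{R_G}(A,R_G)$ vanish for all $i\neq\e$. This means that $A$ is Cohen--Macaulay of dimension $r-\e$. The spectral sequence now embeds $A$ in $C^\e$, so $A$ vanishes in odd degrees. If $\e=0$, then $H^*_T(M)$ is free, and $H^*(M)=H_T^*(M)/\m H_T^*(M)$ by the Eilenberg--Moore spectral sequence. Hence the odd Betti numbers vanish.
\end{proof}

\section{The classification}

We turn to Theorem~\ref{thm:main}, and so assume that the action is effective. A \emph{face} is a component of the fixed point set of a subtorus of $T$. The \emph{rank} of a face is the codimension in $T$ of the subgroup fixing it pointwise. By Proposition~\ref{prop:her}, Theorem~\ref{thm:cm} and formula~\eqref{eq:dim} apply to every face. We shall use three known results.

\begin{thm}[Wilking {\cite[Theorem 2.1, Lemma 2.2]{W1}}]\label{thm:W}
Let $X^m$ be a closed positively curved manifold, and let $N_1$, $N_2$ be closed totally geodesic submanifolds of codimensions $k_1\leq k_2$.
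\begin{enumerate}
\item[(a)] The inclusion $N_1\cap N_2\to N_2$ is $(m-k_1-k_2)$-connected.
\item[(b)] If $X$ is simply connected, $m=6$ and $k_1=2$, then multiplication by some class in $H^2(X)$ maps $H^2(X)$ onto $H^4(X)$.
\end{enumerate}
\end{thm}

\begin{thm}[Nienhaus--Wulle {\cite[Theorem E]{NW}}]\label{thm:NW}
Let $N$ be a fixed point component of an effective isometric $T^2$-action on a closed orientable positively curved manifold. If the weights at $N$ lie on two lines, then $H^*(N)$ is four-periodic and vanishes in odd degrees less than $\dim N$.
\end{thm}

\begin{thm}[Nienhaus {\cite[Theorem C]{N}}]\label{thm:N}
Let a torus of rank at least five act effectively on a closed orientable manifold $X^m$ of even dimension with vanishing odd Betti numbers. If all faces of rank at most two have the cohomology of spheres or of complex or quaternionic projective spaces, then so does $X$.
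\end{thm}

\begin{lem}\label{lem:split}
Let $N$ be a face of positive dimension and of rank at most $r-3$. Then the conclusion of Theorem~\ref{thm:NW} holds for $N$. Moreover there is a face $N'\supset N$, of rank greater by one, such that $N\to N'$ is $(\dim N)$-connected.
\end{lem}

\begin{proof}
This is the reduction used in~\cite{KWW,NW}. Let $S\subset T$ be the largest subtorus fixing $N$. Its weights on the normal space of $N$ span $\Ls^*$, which has dimension at least three. By the Sylvester--Gallai theorem, some plane in $\Ls^*$ contains exactly two of the lines spanned by these weights. The subtori annihilated by the plane and by the two lines define faces $X$, $N_1$, $N_2$ containing $N$. The group $S$ acts on $X$ through a $2$-torus to which Theorem~\ref{thm:NW} applies. Also $N$ is a component of $N_1\cap N_2$, and the intersection is transverse in $X$ along $N$. By Theorem~\ref{thm:W}(a), $N=N_1\cap N_2$, and we may take for $N'$ whichever $N_i$ has the smaller dimension.
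\end{proof}

\subsection{The case of even dimension}

Here $r\geq5$. Proposition~\ref{prop:her} with $S=T$ shows that $M^T$ is finite. For each face $F$, the module $H^*_T(F)$ is free and surjects onto $H^*(F)$. A class $w\in H_T^*(F)$ is determined by its values $w(p)\in R$ at the points $p\in F^T$.

Given weights $y_1,\dots,y_k$ at $p\in M^T$, we write $\langle y_1,\dots,y_k\rangle$ for the face through $p$ of the subtorus they annihilate. Its weights at $p$ are those in the span of the $y_i$. If $q\neq p$ is a fixed point in $\langle y\rangle$, we say that $y$ \emph{leads to} $q$ and that $p$ and $q$ are \emph{adjacent}. In that case $y$ divides $w(p)-w(q)$ for all $w$.

If the algebra $H^*(F)$ has a single generator, then any two points $p\neq q$ of $F^T$ are adjacent in $F$. Indeed, a lift $w$ of the generator generates $H_T^*(F)$ over $R$. Let $f$ be a prime factor of $w(p)-w(q)$. Then $f$ divides the corresponding difference for every class. By~\eqref{eq:loc}, $p$ and $q$ lie in the same component of the fixed point set of $S_{(f)}$, and this torus has codimension at most one.

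\begin{lem}\label{lem:P}
Let $F$ be a face of rank two with the cohomology ring of $S^2\times\HP^j$, $j\geq1$. Then $j=1$. Let $x\in H^2_T(F)$ and $u\in H_T^4(F)$ lift the generators, and let $p\in F^T$. Then:
\begin{enumerate}
\item[(a)] with suitable signs, the weights of $F$ at $p$ are $\alpha$, $\beta$ and $\gamma=\alpha+\beta$, with $\alpha$, $\beta$ independent;
\item[(b)] there is exactly one point $q\neq p$ in $F^T$ with $x(q)=x(p)$;
\item[(c)] the weights can be named so that $\beta$ and $\gamma$ lead to $q$ and $\alpha$ does not, and then $u(p)-u(q)=c\beta\gamma$ with $c\neq0$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $L=Z/S$ be the group of rank two acting on $F$. If $j\geq2$, then $\dim L\geq8$ by~\eqref{eq:dim}, so $L$ is simple. Lift the generator of $H^2(F)$ to $x\in H^2_L(F)$. Since $x^2$ vanishes in $H^4(F)$, it comes from $H^4(BL)$, which is spanned by the Killing form. At each fixed point, $x(p)^2$ is thus a multiple of a definite form in two variables. This forces $x=0$, a contradiction. Hence $j=1$.

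Products of classes of degree two vanish in $H^*(F)$, and $F$ is simply connected by Synge's theorem. By Theorem~\ref{thm:W}(b), $F$ has no closed totally geodesic submanifold of dimension four. So an element of $T$ in the kernel of two of the three weights at $p$ is in the kernel of the third. Any two of the weights therefore generate the same lattice of rank two, and (a) follows.

The class $x$ satisfies a monic quadratic equation over $R$, so it takes at most two values on $F^T$. As $u^2$ is an $R$-linear combination of $1,x,u,xu$, the class $u$ takes at most two values on each level set of $x$. By~\eqref{eq:loc}, $x$ and $u$ together separate the $\chi(F)=4$ fixed points. This proves (b), and also that $u(p)\neq u(q)$. A weight that does not lead to $q$ is proportional to the difference of the two values of $x$, so there is at most one such weight. The others divide the quadratic form $u(p)-u(q)$, which proves (c).
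\end{proof}

\begin{prop}\label{prop:two}
Every face of rank at most two has the cohomology of a sphere or of a complex or quaternionic projective space.
\end{prop}

\begin{proof}
A face of dimension at most four is a point, a $2$-sphere or, by~\cite{HK}, homeomorphic to $S^4$ or $\CP^2$. By~\eqref{eq:dim}, this covers the faces of rank at most one. The remaining faces of rank two have four-periodic cohomology by Lemma~\ref{lem:split}, and no odd cohomology. By~\cite[Proposition~1.5]{KWW} they are either as claimed or have the cohomology of $S^2\times\HP^j$. Call the latter \emph{exceptional}.

Suppose that $N$ is exceptional. Take $x,u,p,q,\alpha,\beta,\gamma$ as in Lemma~\ref{lem:P}, and $N'$ as in Lemma~\ref{lem:split}. Since $N\to N'$ is $6$-connected, $x$ and $u$ extend to $H_T^*(N')$, and $x^2=0$ in $H^4(N')$. Let $V$ be the span of $\alpha$ and $\beta$, and let $Y\neq\emptyset$ be the set of weights of $N'$ at $p$ normal to $N$. The elements of $Y$ are nonzero and proportional modulo $V$. We choose their signs so that they are positively proportional modulo $V$.

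Let $y\in Y$. The class $x$ is not constant on the fixed points of $\langle\alpha,y\rangle$. It therefore gives a nonzero class of square zero in the cohomology of this face, which has dimension at least four. So $\langle\alpha,y\rangle$ is exceptional. By Lemma~\ref{lem:P}, $y$ and a weight $y\pm\alpha$ both lead to one point $s$, with $x(s)=x(p)$. Hence
\[ u(p)-u(s)\equiv c_1y^2\pmod\alpha \]
for some constant $c_1$. We have $s\neq q$, because $y$ does not divide $\beta\gamma$. By Lemma~\ref{lem:P}(b), $s\notin N$.

We claim that $q$ and $s$ are not adjacent in $N'$. Otherwise a weight $z\notin V$ at $q$ leads to $s$. The weight playing the role of $\alpha$ at $q$ is proportional to $\alpha$, so the argument just given shows that $u(s)-u(q)\equiv c_2z^2$ modulo $\alpha$. Adding, we get
\[ c\beta^2\equiv c_1y^2+c_2z^2\pmod\alpha,\qquad c\neq0. \]
The right side can have rank one only if it is a multiple of $y^2$ or of $z^2$. This is impossible since $y,z\notin V$, and the claim follows.

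The faces $\langle\beta,y\rangle$ and $\langle\gamma,y\rangle$ contain the nonadjacent points $q$ and $s$, so they are exceptional too. By Lemma~\ref{lem:P}(a), the finite set $Y$ thus has the following property: for $y\in Y$ and $\delta\in\{\alpha,\beta,\gamma\}$, the line $y+\R\delta$ contains exactly one other element of $Y$, and this element is $y+\delta$ or $y-\delta$.

Take a linear function on $\Lt^*$ that is positive on $\alpha$ and $\beta$, and let $y\in Y$ minimize it. Then $y+\alpha$, $y+\beta$ and $y+\gamma$ lie in $Y$. Since $y+\alpha-\gamma=y-\beta$ does not, $y+\alpha+\gamma$ does. But now $y+\beta$, $y+\beta+\alpha$ and $y+\beta+2\alpha$ are three elements of $Y$ on a line parallel to $\alpha$, a contradiction.
\end{proof}

Theorem~\ref{thm:cm}, Proposition~\ref{prop:two} and Theorem~\ref{thm:N} prove Theorem~\ref{thm:main}(a).

\subsection{The case of odd dimension}

Here $r\geq6$ and $M^T=\emptyset$. Every face has odd dimension and contains a face of rank one. We show by induction on $\rho$ that each face $N$ of rank $\rho$ is a cohomology sphere. For $\rho\leq3$ this follows from Lemma~\ref{lem:split} and Poincar\'e duality.

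Let $\rho\geq4$, and replace $T$ by its quotient of rank $\rho$ acting effectively on $N$. By Theorem~\ref{thm:cm}, $E=H_T^*(N)$ is Cohen--Macaulay of dimension $\rho-1$. We use the following standard fact:
\begin{enumerate}
\item[$(*)$] If a map $B\to B'$ of finitely generated graded $R$-modules has kernel and cokernel of finite length, and $B$ has depth at least two, then the map is split injective.
\end{enumerate}
It holds because $\mathrm{Hom}_R(Q,B)=\Ext^1_R(Q,B)=0$ for $Q$ of finite length.

Let $\Sigma$ be the union of the proper faces of $N$. Outside $\Sigma$ the $T$-action is almost free, so $(*)$ applies to $E\to H_T^*(\Sigma)$. No nonzero element of $H^0_T(\Sigma)$ is annihilated by a power of $\m$, as one sees by restricting to orbits. Hence $H^0(\Sigma)=\R$, and $\Sigma$ is connected.

Call two rank one faces of $N$ \emph{related} if they lie in a common face of rank at most two. A proper face $F$ is an odd-dimensional cohomology sphere by induction. By Smith theory, the fixed point set in $F$ of any subtorus is then empty or connected. It follows that any two rank one faces of $F$ are related. The relation is transitive, because two faces of rank at most two that share a rank one face lie in a face of rank at most three, which is proper. Each proper face thus determines a single equivalence class. Proper faces that meet share a rank one face, so they determine the same class. Since $\Sigma$ is connected, there is only one class.

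Now let $S\subset T$ be a nontrivial subtorus, and let $C_1,C_2\subset N^S$ be rank one faces, fixed by the subtori $S_1,S_2\supset S$ of codimension one. They lie in a common proper face $F$. The fixed point set of $(S_1\cap S_2)^0$ in $F$ is connected, contains both of them, and lies in $N^S$. So $N^S$ is empty or connected, and in the latter case it is a cohomology sphere without $T$-fixed points. By the Gysin sequence, $H_T^*(N^S)$ is generated by $1$ as an $R$-module. By~\eqref{eq:loc}, $E/R\cdot1$ has finite length.

All associated primes of $E$ have height one, so the annihilator of $1\in E$ is a principal ideal $(f)$. The module $R/(f)$ has depth $\rho-1\geq2$, and $E$ has no nonzero submodule of finite length. Hence $(*)$ gives $E=R/(f)$. By the Eilenberg--Moore spectral sequence,
\[ \dim H^*(N)\leq\dim\mathrm{Tor}^R(R/(f),\R)=2, \]
and $N$ is a cohomology sphere. The case $N=M$ is Theorem~\ref{thm:main}(b).

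\subsection{The case of large dimension}

A compact Lie group of rank at most four has dimension at most $52$, and one of rank at most five has dimension at most $55$. If neither (a) nor (b) holds, then~\eqref{eq:dim} gives $n\leq56$ for even $n$ and $n\leq59$ for odd $n$. So (c) implies (a) or (b), and Theorem~\ref{thm:main} is proved.

\end{document}
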